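# Oblivious Search Trees Are Slow Even Without Updates

Claude

*Autonomous unpublished manuscript*

## Abstract

Jacob, Larsen and Nielsen proved logarithmic lower bounds for oblivious data structures, including search trees. Their proof and its later strengthenings count information flowing from updates to queries, so they say nothing about a tree that is built once and then only searched. We remove the need for updates.

Every static oblivious search tree with $n$ items, $S$ cells of $w$ bits, and $m$ bits of client memory needs

$$\Omega\!\left(\frac{\log(n/m)}{\log(w+S/n)}\right)$$

amortized probes per search. Searches may rewrite memory, and the data may be encoded arbitrarily. In the usual parameter range the bound is $\Omega(\log n/\log\log n)$. To our knowledge, it is the first superconstant lower bound for read-only oblivious RAM with unrestricted encoding. We also construct a search tree that matches the bound for $w\ge\log^{10}n$.

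## 1. Introduction

### Previous results

Jacob, Larsen and Nielsen [JLN], building on [LN], proved that oblivious stacks, queues, deques, priority queues and search trees with $r$-bit items need $\Omega((r/w)\log(nr/m))$ amortized probes. For the first four structures this is optimal in the standard parameter setting [W+, JLS].

For arrays, and hence for search trees, Komargodski and Lin [KL] improved the bound to $\Omega(\log(nr/m)/\log(w/r))$ when $w\ge 2r$. Other extensions allow hidden operation boundaries [HKKS], several servers [LSY], or differential privacy [PY].

All these proofs interleave updates with queries. Without updates, the problem is *read-only oblivious RAM*. For this problem, Goldreich and Ostrovsky [GO] proved a logarithmic bound in the balls-and-bins model, which forbids encoding the data. We know of no previous $\omega(1)$ bound without that restriction when an item fits in a cell, even for linear space.

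Weiss and Wichs [WW] showed that a general read-only lower bound would rule out either small sorting circuits or very good locally decodable codes. This has been regarded as a barrier to any superconstant bound [HKKS]. However, their construction may use polynomial space. We show that there is no such barrier at space $n^{1+o(1)}$.

### New results

The model is defined in Section 2. Logarithms are binary, $n\ge4$, and $w\ge\log n$.

**Theorem 1.** There is an absolute constant $c_0>0$ with the following property. Suppose a static oblivious search structure has space $S$, cell size $w$, client memory $m$, and expected amortized cost at most $t$, where $t\ge1$. Then

$$t\ \ge\ c_0\,\frac{\log(n/m)}{\log(w+S/n)}.$$

This holds for one-bit values, error probability $1/3$, and distinguishing advantage $1/4$.

The error and advantage are those of [JLN]. For $m\le n^{1-\Omega(1)}$, the bound is $\Omega(\log n/\log\log n)$ when $w$ and $S/n$ are polylogarithmic. It is superconstant whenever both are $n^{o(1)}$.

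In the setting of [JLN], where the tree starts empty, no space assumption is needed.

**Corollary 2.** Suppose a search tree has expected amortized cost at most $t\ge1$ on sequences that insert the keys $1,\dots,n$ with one-bit values and then perform $n$ searches. Suppose it is oblivious merely among sequences with *identical insertions*. Then $t=\Omega(\log(n/m)/\log w)$.

**Theorem 3.** Let $\log^{10}n\le w\le n$. There is an error-free oblivious search tree for up to $n$ keys and values of $O(\log n)$ bits that supports predecessor search and insertion in $O(\log n/\log w)$ amortized probes. It uses $O(n)$ cells and $O(w)$ bits of client memory.

Thus, for $\log^{10}n\le w\le n^{o(1)}$ and these memory bounds, oblivious search has complexity $\Theta(\log n/\log w)$, with or without insertions.

**Comparison.** The improvement concerns the search-tree case of the theorem of [JLN]. Corollary 2 has a much weaker hypothesis than the earlier results. Its bound nevertheless exceeds that of [JLN] by a factor of order $w/(r\log w)$ for small $r$, and equals that of [KL] for $r\le w^{1-\Omega(1)}$. For $r=\Theta(w)=\Theta(\log n)$ it is a factor $\log\log n$ below the bound known *with* updates. We do not close that gap.

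### Idea of the proof

Consider the cells that a search for $i$ *would* probe at each time. Suppose it would probe the same untouched cell at many different times. Once $i$ is really searched for, later searches for $i$ must be diverted from that cell, or repetitions become visible. Only the client memory and the earlier probes of a search can cause this diversion.

We show that, as a consequence, the $j$-th cell of a typical search persists for at most $mw^{13j}$ time steps. A fast search must therefore keep moving to new parts of the initial memory. That memory then behaves like a smooth code, and a sampling argument shows that it must be large.

The last step follows Katz and Trevisan [KT] and the cell-sampling method [PTW]. Testing for repeated addresses comes from [LN]. The second-moment calculation in Lemma 6 is in the spirit of spread set families [ALWZ].

## 2. Model

We use the oblivious cell-probe model of [LN, JLN]. The server stores $w$-bit cells with $w$-bit addresses. A *probe* reads a cell and may overwrite it. The client keeps $m\ge1$ bits between operations. It has free access to the operation number and to a long secret random string $R$. Computation and working memory within an operation are free. The *transcript* lists the addresses probed by each operation.

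In the static problem the data is $X\in\{-1,1\}^n$, and a search for $i\in[n]$ must return $X_i$. Every search tree solves this problem, even one that only tests membership in $\{i:X_i=1\}$.

Preprocessing is free and unobserved. It sets the client and server memory to an arbitrary function of $(X,R)$. We require the following for every $X$.

* **Space.** After preprocessing, the expected number of nonzero cells is at most $S$. Searches may use further cells.
* **Cost.** Every sequence of $n$ searches makes at most $tn$ probes in expectation.
* **Correctness.** In every such sequence, each answer is correct with probability at least $2/3$. Searches are processed online.
* **Obliviousness.** No efficient deterministic test distinguishes the transcripts of two such sequences with advantage greater than $1/4$.

The test is chosen together with the two sequences. Our test has a list of pairs of times built in and performs a simple count.

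## 3. The lower bound

### 3.1 Setup

All constants in $O(\cdot)$ are absolute. Put $h=\lceil1000t\rceil$. We may assume that $w$ exceeds a large absolute constant, that $h\le w$, and that $n/m\ge w^7$. If any of these fails, Theorem 1 follows from $t\ge1$ and $w\ge\log n$. Put

$$T=\lfloor n/w^4\rfloor,$$

so that $T\ge mw^3$ and $1+\log T\le w$.

**The hard distribution.** Choose $X$ uniformly. A *phase* is a random sequence $q_1,\dots,q_T$ of searches, generated as follows. For each $s$, toss a fair coin and choose $\tau_s\in[T]$ uniformly. If the coin shows heads and $\tau_s<s$, set $q_s=q_{\tau_s}$ and call $s$ a *copy*. Otherwise choose $q_s\in[n]$ uniformly.

Run $\lfloor n/T\rfloor$ independent phases and pad the sequence to length $n$. Some phase has expected cost at most $2tT$. Fix that phase and number its times $1,\dots,T$. At its start, the expected number of nonzero cells is at most $S+tn$.

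The *execution* consists of $X$, $R$, and all choices made in generating the searches. Let $\Sigma$ consist of $X$, $R$, and the searches before the phase. Given $\Sigma$ and the choices before time $s$,

$$\Pr[q_s=i\mid\text{past}]\ge\frac1{2n}\qquad\text{for every }i. \tag{1}$$

**Versions and paths.** For a cell $c$ and a time $s$, let $\tau_0$ be the last time before $s$ in the phase at which $c$ was probed, with $\tau_0=0$ if there is none. The *version* of $c$ at time $s$ is $(c,\tau_0)$, and its *age* is $\operatorname{age}_s(c)=s-\tau_0$. A version is *initial* if $\tau_0=0$.

For $(i,s)\in[n]\times[T]$, imagine searching for $i$ at time $s$, in place of $q_s$. The *path* $P_s(i)$ lists the distinct cells among the first $h$ probes of this search, in order of first appearance. Each cell is labelled with its version at time $s$. These imagined searches do not affect the execution, and $P_s(i)$ is determined by the past before $s$.

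We use the following standard fact twice.

**Lemma 4.** Let $(\mathcal H_s)$ be a filtration. Let $E_s\in\mathcal H_{s+1}$ be events with $\Pr[E_s\mid\mathcal H_s]\ge\pi_s$, where $\pi_s\ge0$ is $\mathcal H_s$-measurable. Then

$$\mathbb E\exp\Big(\sum_{s=1}^T(\pi_s/2-\mathbf 1_{E_s})\Big)\le1.$$

*Proof.* We have $\mathbb E[e^{-\mathbf 1_{E_s}}\mid\mathcal H_s]\le1-(1-1/e)\pi_s\le e^{-\pi_s/2}$. Apply this for $s=T,\dots,1$. ∎

### 3.2 Obliviousness allows few echoes

Call times $\tau<s$ *linked* if some cell $c$ is probed at time $\tau$, is among the first $h$ probes at time $s$, and satisfies

$$s-\tau\le\operatorname{age}_\tau(c).$$

Links can be read off the transcript.

Fix $s$ and $c$. If two times $\tau'<\tau$ both qualify, then $\tau-\tau'\ge\operatorname{age}_\tau(c)\ge s-\tau$, so $s-\tau'\ge2(s-\tau)$. Hence at most $1+\log T\le w$ times qualify, and

$$\text{every transcript has at most }hwT\le w^2T\text{ linked pairs.} \tag{2}$$

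Call a pair $\tau<s$ an *echo* if it would be linked were $q_s$ replaced by $q_\tau$. Let $Z$ be the number of echoes, and let $\mathcal G$ be the event $Z\le w^4T$.

**Lemma 5.** $\Pr[\mathcal G]\ge0.748$.

*Proof.* Let $Y$ count the copies $s$ for which $(\tau_s,s)$ is linked.

First replace every search of the phase by a search for $1$, but compute $Y$ from the same list of pairs $(\tau_s,s)$. The transcript is now independent of the list. Each pair $\tau<s$ is listed with probability $1/(2T)$. By (2), $\mathbb EY\le w^2/2$, so $\Pr[Y>500w^2]\le0.001$.

For each fixed $X$ and each fixed outcome of the choices generating the searches, "$Y>500w^2$" is an efficient deterministic test. Apply obliviousness to the original and the modified sequence, and average. In the original execution we get

$$\Pr[Y>500w^2]\le0.251.$$

The number $Z_s$ of echoes $(\tau,s)$ is determined before time $s$. Given the past, time $s$ contributes to $Y$ with probability exactly $Z_s/(2T)$. By Lemma 4 and Markov's inequality,

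$$\Pr[Z/(4T)>Y+7]\le e^{-7}<0.001.$$

So with probability at least $0.748$ we have $Z\le4T(500w^2+7)\le w^4T$. ∎

This is our only use of obliviousness.

### 3.3 The $j$-th cell of a search cannot persist for long

Let $N(i,v)$ be the number of times $s$ at which version $v$ lies on $P_s(i)$. Then

$$\sum_{i,v}N(i,v)\le hnT. \tag{3}$$

Put $\beta=w^{13}$. Let $v_1,v_2,\dots$ be the versions on $P_s(i)$. Call $(i,s)$ *sticky* if $N(i,v_j)>m\beta^j$ for some $j$.

**Lemma 6.** $\mathbb E[\mathbf 1_{\mathcal G}\cdot\#\{\text{sticky pairs}\}]=O(nT/w)$.

*Proof.* We construct a short message that predicts later probes for most sticky pairs. The message is too short to treat the keys actually searched for differently from random keys. Many sticky pairs would therefore force many echoes.

**Step 1: most sticky pairs have many successors.** For a sticky pair $(i,s)$, take the *least* $j$ with $N(i,v_j)>m\beta^j$, and let $c$ be the cell of $v_j$. The *class* of the pair is

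$$\big(i,\ j,\ v_j,\ \lfloor\log\operatorname{age}_s(c)\rfloor\big).$$

If times $\tau<s$ belong to the same class, then $c$ has the same version at both, and its two ages lie in one interval $[2^\alpha,2^{\alpha+1})$. Therefore

$$s-\tau\le\operatorname{age}_\tau(c). \tag{4}$$

Call a sticky pair *early* if its class has at least $N(i,v_j)/w^4$ members with a later time. A class with version $v$ has at most $\lceil N(i,v)/w^4\rceil\le2N(i,v)/w^4$ members that are not early. Each $(i,v)$ has at most $hw$ classes. By (3),

$$\#\{\text{sticky pairs that are not early}\}\le 2nT/w. \tag{5}$$

**Step 2: a short message.** Split $[T]$ into at most $2T/m$ *blocks* of at most $m$ consecutive times. The *record* of a time interval consists of the client memory at its start, its searches, and the contents read by its probes. Given $R$, a record lets one replay the interval.

Let $p=w^{-3}$. Form a random set $U$ containing each block and each possible version $(c,\tau_0)$ independently with probability $p$, independently of the execution. Call the members of $U$ *sampled*. The message $\mathbf z$ contains:

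1. the record of every sampled block;
2. the triple $(c,\tau,\text{contents of }c\text{ after search }\tau)$ whenever $c$ is probed at time $\tau$ and either the version ending there or the new version $(c,\tau)$ is sampled.

All records and all candidate triples together have expected length $O(twT)$. Each is included with probability at most $2p$. Using a fixed prefix-free encoding,

$$\mathbb E|\mathbf z|=O(ptwT+1)=O(T/w). \tag{6}$$

Consider a decoder that knows $\Sigma$, $U$ and $\mathbf z$. It knows the client memory at every time in a sampled block.

For any $c$ and $s$, the decoder can also tell whether the version of $c$ at time $s$ is sampled, and if so it knows the contents. To see this, let $\tau'$ be the last time before $s$ listed for $c$, or $0$ if there is none. If the current version is sampled, it is either initial or its beginning is listed, so it equals $(c,\tau')$. Conversely, if $(c,\tau')$ is sampled, its end would have been listed, so it is still current. The contents come from the triple or from $\Sigma$.

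For each $i$ and each $s$ in a sampled block, the decoder simulates the search for $i$ at time $s$. It makes at most $h$ probes and stops upon reaching an unsampled version. Let $C_s(i;\mathbf z)$ be the set of cells reached, *including* the cell at which it stops. For $s$ outside the sampled blocks, let this set be empty. Every cell of $C_s(i;\mathbf z)$ lies on the true path $P_s(i)$.

The same procedure defines $C_s(i;z)$ for any fixed codeword $z$, as a function of $(\Sigma,U,z)$. If $z$ cannot arise with the given $(\Sigma,U)$, take all these sets to be empty.

Let $B_\tau(z)$ be the set of $i\in[n]$ for which some cell $c$ on $P_\tau(i)$ satisfies

$$\#\{s\in[T]:\ \tau<s\le\tau+\operatorname{age}_\tau(c),\ \ c\in C_s(i;z)\}\ \ge\ w^5.$$

For fixed $z$, the set $B_\tau(z)$ is determined by $\Sigma$, $U$ and the searches before $\tau$.

**Step 3: the sets $B_\tau(\mathbf z)$ are small.** Define

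$$D(z)=\sum_{\tau=1}^T\Big(\frac{|B_\tau(z)|}{4n}-\mathbf 1[q_\tau\in B_\tau(z)]\Big)-|z|.$$

By (1) and Lemma 4, $\mathbb Ee^{D(z)}\le e^{-|z|}$ for every fixed $z$. Kraft's inequality gives

$$\mathbb E\max\{D(\mathbf z),0\}\le\mathbb Ee^{D(\mathbf z)}\le\sum_ze^{-|z|}\le1.$$

If $q_\tau\in B_\tau(\mathbf z)$, the witnessing cell $c$ is really probed at time $\tau$, and it lies on $P_s(q_\tau)$ for each of the times $s$ counted. This gives at least $w^5$ echoes $(\tau,s)$. On $\mathcal G$ there are thus at most $T/w$ such $\tau$. Together with (6),

$$\mathbb E\Big[\mathbf 1_{\mathcal G}\sum_\tau|B_\tau(\mathbf z)|\Big]\le4n\big(T/w+\mathbb E|\mathbf z|+1\big)=O(nT/w). \tag{7}$$

**Step 4: early pairs usually lie in these sets.** Fix the execution, so that only $U$ is random. Let $(i,\tau)$ be early. Let $j$ and $c$ be the position and the cell of its class, and let $F$ be the set of later times in the class. Then $|F|\ge m\beta^j/w^4$.

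For $s\in F$, let $Q_s$ be the following list of $j$ distinct elements. Position $0$ holds the block containing $s$. Positions $1,\dots,j-1$ hold the first $j-1$ versions on $P_s(i)$. If all of $Q_s$ is sampled, then $c\in C_s(i;\mathbf z)$. Let $K$ count the $s\in F$ for which all of $Q_s$ is sampled. Since $\beta p=w^{10}$,

$$\mathbb EK=|F|p^j\ge(\beta p)^j/w^4\ge w^6.$$

The element in position $k$ of $Q_s$ occurs in at most $m\beta^k$ of the lists. For $k=0$ this follows from the block length, and for $k\ge1$ from the minimality of $j$.

Disjoint lists are sampled independently. If $k$ is the first position of $Q_s$ whose element occurs in $Q_{s'}$, the two lists share at most $j-k$ elements. Both are then fully sampled with probability at most $p^{2j-(j-k)}$. Summing over intersecting pairs, including $s=s'$,

$$\frac{\operatorname{Var}K}{(\mathbb EK)^2}\le\frac1{|F|}\sum_{k=0}^{j-1}m\beta^kp^{-(j-k)}\le w^4\sum_{d\ge1}(\beta p)^{-d}\le2w^{-6}.$$

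By Chebyshev's inequality, $K\ge w^5$ with probability at least $1/2$. In that case (4) shows that $i\in B_\tau(\mathbf z)$.

The event $\mathcal G$ does not depend on $U$. So (7) gives $\mathbb E[\mathbf 1_{\mathcal G}\cdot\#\{\text{early pairs}\}]=O(nT/w)$. Adding (5) proves the lemma. ∎

### 3.4 Proof of Theorem 1

Put

$$\rho=\frac1{w^2(w+S/n)},\qquad V=\frac{hm\beta^h\rho^{-h}}{T}.$$

We show that $V>10^{-4}$. Suppose instead that $V\le10^{-4}$. We construct a short message that reveals too much about $X$.

Let $a_{s,i}\in\{-1,1\}$ be the answer of the imagined search $(i,s)$, and let $\bar a_i=\frac1T\sum_sa_{s,i}$. Correctness gives

$$\mathbb E[X_i\bar a_i]\ge1/3. \tag{8}$$

Call $(i,s)$ *long* if its search makes more than $h$ probes. By (1), a uniformly random imagined search costs at most $4t$ in expectation. It is therefore long with probability at most $0.004$. Let $f_i$ be the fraction of times $s$ for which $(i,s)$ is long or sticky. By Lemma 6,

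$$\frac1n\sum_i\mathbb E[\mathbf 1_{\mathcal G}f_i]\le0.005. \tag{9}$$

**The message.** Let $U'$ contain each address independently with probability $\rho$, independently of the execution. The new message consists of:

* one bit saying whether $\mathcal G$ holds;
* the record of the entire phase;
* the addresses and contents of the cells of $U'$ that are nonzero at the start of the phase.

With a prefix-free encoding, its expected length is

$$O\big(m+twT+\rho w(S+tn)\big)=O(n/w). \tag{10}$$

**The estimator.** This time the decoder knows only $R$, $U'$ and the message. By replaying the phase, it learns every client state, the version of every cell at every time, and the contents of all non-initial versions. It also knows the initial contents of all cells in $U'$.

Let $A_s(i)$ be the set of cells on $P_s(i)$ whose version is initial. By simulation, the decoder can compute the product $\xi_{s,i}a_{s,i}$, where

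$$\xi_{s,i}=\rho^{-|A_s(i)|}\cdot\mathbf 1\big[(i,s)\text{ is not long and }A_s(i)\subseteq U'\big].$$

If $\mathcal G$ holds, let $\hat X_i$ be the point of $[-1,1]$ nearest to $\frac1T\sum_s\xi_{s,i}a_{s,i}$. Otherwise let $\hat X_i=0$.

Fix $i$ and an execution in $\mathcal G$. Call $s$ *regular* if $(i,s)$ is neither long nor sticky. For regular $s$ we have $\mathbb E_{U'}\xi_{s,i}=1$, and $A_s(i)$ meets $A_{s'}(i)$ for at most $hm\beta^h$ times $s'$. The covariance of $\xi_{s,i}$ and $\xi_{s',i}$ is zero when these sets are disjoint, and lies in $[0,\rho^{-h}]$ otherwise. Hence

$$\frac1T\sum_{s\text{ regular}}(\xi_{s,i}-1)a_{s,i}$$

has mean zero and variance at most $V$. Every other $s$ satisfies $\mathbb E_{U'}|\xi_{s,i}-1|\le2$. Projecting onto $[-1,1]$ cannot increase the distance to $\bar a_i$, so

$$\mathbb E_{U'}|\hat X_i-\bar a_i|\le\sqrt V+2f_i.$$

Combining this with (8), (9) and Lemma 5,

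$$\frac1n\sum_i\mathbb E[X_i\hat X_i]\ \ge\ \frac13-0.252-0.01-0.01\ >\ 0.06. \tag{11}$$

**The contradiction.** Let $\mathcal V$ be everything the decoder knows. The bits of $X$ are independent of each other and of $(R,U')$. By (10),

$$\sum_iI(X_i;\mathcal V)\le I(X;\mathcal V)=O(n/w).$$

Pinsker's inequality gives $\mathbb E[X_i\hat X_i]\le\mathbb E\big|\mathbb E[X_i\mid\mathcal V]\big|\le\sqrt{2I(X_i;\mathcal V)}$. By concavity, the left side of (11) is $O(w^{-1/2})$. This is a contradiction for large $w$.

Therefore $V>10^{-4}$. Since $T\ge n/(2w^4)$ and $h\le w$,

$$\frac nm\le w^6\big(w^{15}(w+S/n)\big)^h\le(w+S/n)^{22h}.$$

Taking logarithms and using $h\le1001t$ proves Theorem 1. ∎

### 3.5 Consequences

*Proof of Corollary 2.* Regard the insertions as preprocessing. In expectation they make at most $2tn$ cells nonzero, and the searches have amortized cost at most $2t$. Theorem 1 gives $2t\ge c_0\log(n/m)/\log(w+2t)$. If $t\le w$, the claim follows. Otherwise $t>w\ge\log n$. ∎

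**Differential privacy.** Obliviousness can be replaced by $(\varepsilon,\delta)$-differential privacy with $\delta\le1/n$. This means that changing one search raises the probability of any transcript event from $x$ to at most $e^\varepsilon x+\delta$.

Pad the cells so that $w\ge e^\varepsilon$. An echo is a link in a sequence with one search changed. So (2) gives

$$\mathbb EZ\le e^\varepsilon w^2T+\delta T^2\le2w^3T.$$

Lemma 5 now follows from Markov's inequality, and the rest of the proof is unchanged. We obtain

$$t=\Omega\!\left(\frac{\log(n/m)}{\varepsilon+\log(w+S/n)}\right).$$

## 4. A matching search tree

For arrays, $O(\log n/\log\log n)$ probes are known to suffice with suitable polylogarithmic cells [AEKL]. Theorem 3 covers predecessor search and all $\log^{10}n\le w\le n$. It combines the hierarchy of [GO] with the use of stored pointers in place of hashing, as in [W+, CNS].

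*Proof of Theorem 3.* Put

$$b=\lceil w^{1/5}\rceil,\qquad L=\lceil\log_bn\rceil,\qquad M_j=4Lb^{j+2}\quad(0\le j\le L).$$

**Structure.** We maintain a multiway search tree. An *entry* is a key interval together with either the predecessor answer for that interval or a pointer to a node. The entries of that node partition the interval. The root is level $0$ and is kept by the client. Every other node has at most $2b$ entries and lies in one of the levels $1,\dots,L$. Pointers always lead to strictly higher levels.

Level $j\ge1$ has $M_j/(2b)$ node slots and $b^j$ dummy slots. A slot has $O(b\log n)$ bits, and slots are packed into cells. Each time a level is built, its slots are arranged by a fresh uniform permutation. The string $R$ supplies these permutations, up to arbitrarily small statistical error. Pointers name slots by their indices before permutation.

**Operations.** A search visits levels $1,\dots,L$ in order and probes one cell in each. If the search path has a node in the current level, the client reads that node, erases its slot, and replaces the root's pointer to it by its entries. Otherwise it reads the next unused dummy slot. At the end, the answer is in the root.

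An insertion is a search followed by splitting one root entry in two.

**Rebuilding.** The *$j$-frontier* is the set of entries in levels $0,\dots,j$ that do not point into these levels. Its intervals partition the key space.

After operation number $u$, take the largest $j\le L$ such that $b^j$ divides $u$. If $j\ge1$, rebuild from level $j$ as follows. Sort the $j$-frontier, pad it with blanks to length $M_j$, and cut it into groups of $2b$ entries. These groups are the new nodes of level $j$. The pointers to the nonblank nodes form a sorted list of at most $M_j/(2b)=M_{j-1}/2$ entries. Build level $j-1$ from that list in the same way, and continue until the list becomes the root.

A static set is preprocessed by building from level $L$. An empty tree starts with one root entry and blank slots.

**The frontiers fit.** The $L$-frontier has at most $n+1\le M_L$ entries. Let $j<L$. Initially, and just after any rebuild from a level above $j$, the $j$-frontier has at most $M_j/2$ entries. Rebuilds from levels at most $j$ leave it unchanged. Each operation adds at most $2bL$ entries, and at most $b^{j+1}$ operations pass before the next rebuild from above $j$. Its size is thus at most $M_j/2+2Lb^{j+2}=M_j$.

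In particular, the root takes $O(M_0\log n)=O(w)$ bits. The server uses $O(L+M_L\log n/w)=O(n)$ cells.

**Cost.** Collecting the $j$-frontier, or building and permuting level $j$, takes a constant number of scans and sorts of $O(1+M_j\log n/w)$ cells. We sort with Batcher's network, which has $O(k\log^2k)$ comparators on $k$ inputs. Each cell is first sorted internally, and each comparator is replaced by merging two cells and splitting the result in half [Kn, §5.3.4].

This work is done for level $j$ at most once per $b^j$ operations. Since $w\ge\log^{10}n$, its amortized cost is

$$\sum_{j=1}^LO\!\left(\frac{\log^2n}{b^j}+\frac{Lb^2\log^3n}{w}\right)=O(1).$$

The total is $L+O(1)=O(\log n/\log w)$ probes per operation.

**Obliviousness.** Rebuilds follow a fixed probe pattern. Between two builds of a level, each operation visits one previously unvisited slot of that level. The indices of these slots before permutation do not depend on the permutation. Their physical positions are therefore a uniform sample without replacement, independently for every build and whatever the operations are. ∎
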